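\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\kg}{\mathfrak g}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
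\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Id}{Id}

\title[Khintchine dichotomy for Furstenberg measures]{Khintchine dichotomy and Schmidt estimates for Furstenberg measures in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq2$. We prove that the theorems of Khintchine and Schmidt hold for the Furstenberg measure of every finitely supported Zariski-dense random walk on $\SL_{d+1}(\R)$ with algebraic entries. This includes walks on thin subgroups of $\SL_{d+1}(\Z)$, for which the one-dimensional statement is false. It applies to the Rauzy gasket and to vectors with random bounded Jacobi--Perron digits.

The result comes from the exponential equidistribution of expanding translates in the space of lattices. The main new tool is a chain of random walks in Levi subgroups which carries entropy from the Lyapunov direction to the singular direction governing rational approximation.
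\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an integer $d\geq2$ and put $G=\SL_{d+1}(\R)$. In the chart $x\mapsto[x:1]$ of projective space, $G$ acts on $\R^d$ by linear fractional maps. Let $\mu$ be a probability measure on $G$, and let $\Gamma_\mu$ be the group generated by its support. Our standing assumptions are that $\Gamma_\mu$ is \emph{Zariski-dense} in $G$ and that $\mu$ has a \emph{finite exponential moment}, that is, $\int\|g\|^\eps\,d\mu(g)<\infty$ for some $\eps>0$. Exactly one probability measure $\nu$ on projective space then satisfies
\[
\nu=\int_G g_\star\nu\,d\mu(g).
\]
It is called the \emph{Furstenberg measure} of $\mu$. Hyperplanes are $\nu$-null, so we regard $\nu$ as a measure on $\R^d$.

\begin{example}
The inverse branches of the Jacobi--Perron algorithm are the maps
\[
(x_1,x_2)\mapsto\Bigl(\frac1{x_2+b},\frac{x_1+a}{x_2+b}\Bigr).
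\]
Draw the digits $(a,b)$ independently from a finite set of integer pairs with $0\leq a<b$, not contained in a line. The vector with these digits is distributed according to a Furstenberg measure. Indeed, the Zariski closure of $\Gamma_\mu\subseteq\SL_3(\Z)$ contains all translations and a cyclic permutation matrix, so it is $G$. The Bernoulli measures on the Rauzy gasket form another family of examples, given by the three Arnoux--Rauzy matrices.
\end{example}

We want to know how well $\nu$-typical vectors are approximated by rational ones. Questions of this kind go back to Mahler \cite{Mah84}, for the Cantor set, and to Kleinbock--Lindenstrauss--Weiss \cite{KLW04}, who asked which fractal measures obey Khintchine's theorem.

For a non-increasing function $\psi:\N\to\R_{\geq0}$, let $W(\psi)$ be the set of $x\in\R^d$ for which
\[
\|qx-\mathbf p\|_\infty<\psi(q)
\]
has infinitely many solutions $(\mathbf p,q)\in\Z^d\times\N$. Khintchine showed that $W(\psi)$ is Lebesgue null if $\sum\psi(q)^d$ converges, and conull otherwise. In the second case Schmidt \cite{Sch60} counted the solutions. We prove that both results hold for $\nu$.

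\begin{thm}[Khintchine and Schmidt for Furstenberg measures]\label{thm:main}
Let $d\geq2$ and let $\mu,\nu$ be as above. Assume that $\mu$ is supported either on finitely many matrices with algebraic entries, or on $\SL_{d+1}(\Z)$. For every non-increasing $\psi:\N\to\R_{\geq0}$,
\[
\nu(W(\psi))=\begin{cases}0&\text{if }\sum_q\psi(q)^d<\infty,\\ 1&\text{if }\sum_q\psi(q)^d=\infty.\end{cases}
\]
In the divergent case, for $\nu$-almost every $x$, as $n\to\infty$,
\[
\bigl|\{(\mathbf p,q)\in\Z^d\times\{1,\dots,n\}:\|qx-\mathbf p\|_\infty<\psi(q)\}\bigr|\sim2^d\sum_{q=1}^n\psi(q)^d.
\]
\end{thm}

There is no separation assumption, and the dimension of $\nu$ may be arbitrarily small. The condition $d\geq2$ is necessary. On the line, the law of a continued fraction with independent digits in $\{1,2\}$ is the Furstenberg measure of a walk on $\SL_2(\Z)$, and it is carried by badly approximable numbers. Theorem~\ref{thm:main} shows that this arithmetic obstruction disappears in higher rank.

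\medskip
We now describe the earlier work. Weiss and Kleinbock--Lindenstrauss--Weiss (see \cite{KLW04}) treated the functions $\psi(q)=q^{-1/d-\eps}$ for friendly measures. The functions $\psi(q)=\eps q^{-1/d}$ were treated by Einsiedler--Fishman--Shapira \cite{EFS11}, Simmons--Weiss \cite{SW19} and Prohaska--Sert--Shi \cite{PSS23}, for various self-similar, M\"obius and self-affine systems. The first complete dichotomy is due to Khalil--Luethi \cite{KL23}, for rational self-similar measures of large dimension. B\'enard--He--Zhang then settled the case of all irreducible self-similar measures, on the line \cite{BHZ24} and in $\R^d$ \cite{BHZ25}. The latter paper is our starting point. It has since been extended to $C^{1+\alpha}$ images of self-similar measures by Shao \cite{Sha26}, and to weighted approximation on products of self-similar measures by Aggarwal--Gorodnik \cite{AG26} and Zhang \cite{Zha26}. All these dichotomies rest on an underlying system of similarities. The systems considered here are both non-linear and non-conformal, so Theorem~\ref{thm:main} also bears on Shao's question about general repellers \cite[Problem 5.1]{Sha26}.

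\medskip
Theorem~\ref{thm:main} follows from a statement about the space $X=G/\SL_{d+1}(\Z)$ of unimodular lattices. Let $m_X$ be its Haar probability measure, and let $\cS(f)$ be the $C^l$-norm of a function on $X$, for a fixed large $l$. Put
\[
a_t=\diag\bigl(e^{\frac t{d+1}},\dots,e^{\frac t{d+1}},e^{-\frac{dt}{d+1}}\bigr),\qquad
u(x)=\begin{pmatrix}\Id_d&-x\\0&1\end{pmatrix}.
\]
Let $\check\mu$ be the image of $\mu$ under inversion. We call $z\in X$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item[(A)] the orbit $\Gamma_\mu z$ is finite;
\item[(B)] for some $C,c>0$ we have $|\check\mu^{*n}*\delta_z(f)-m_X(f)|\leq C\cS(f)e^{-cn}$ for all $n$ and $f$.
\end{itemize}

\begin{thm}[Effective equidistribution of expanding Furstenberg measures]\label{thm:dyn}
Let $d\geq2$, let $\mu$ satisfy the standing assumptions, and let $z\in X$ be admissible. There are $C,c>0$ such that for all $t\geq0$ and all smooth $f$,
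\[
\Bigl|\int_{\R^d}f(a_tu(x)z)\,d\nu(x)-m_X(f)\Bigr|\leq C\cS(f)e^{-ct}.
\]
\end{thm}

Algebraicity is used only to check that $\Z^{d+1}$ is admissible, by means of a theorem of B\'enard--He \cite{BH25}. We do not prove admissibility for general walks with transcendental entries. For those, the conclusion of Theorem~\ref{thm:main} is obtained only under (A) or (B).

\medskip
Here is the difficulty. For a self-similar measure, the translate by $a_t$ is essentially the distribution of a random walk on $X$. A Zariski-dense walk instead follows its Lyapunov vector $\lambda$, which lies inside the Weyl chamber, whereas $\log a_t$ lies on an edge. The two lattices differ by an exponentially large matrix which is correlated with the walk. Moreover, in case (A) the walk does not equidistribute at all. The proof has three steps.

First, we join $0$ to $\log a_t$ by a polygonal path with $d$ segments. The first segment is parallel to $\lambda$. Along the later ones, the lattice performs a random walk in the smaller and smaller subgroups $\SL_d,\dots,\SL_2$. Up to small errors, the steps of these walks do not depend on the distant past. We regard the distant past as producing a cloud of points, all moved by the same steps.

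Second, we show that a cloud of nearly full dimension at scale $e^{-r}$ keeps this property for a time equal to \emph{any} fixed multiple of $r$. A subcritical projection inequality, averaged over scales, shows that a step of length $\tau$ costs only $O(\tau^2/r)$ in entropy. Short steps therefore make the total loss small.

Third, we produce such a cloud. In case (B) it is given at the end of the first segment. In case (A) it is created along the second segment. There the past of the walk reappears as a measure of positive dimension on a horospherical subgroup, and Bourgain's projection theorem raises this dimension to nearly $d$. This step needs a second segment, hence $d\geq2$.

The passage from positive dimension to high dimension and then to equidistribution follows \cite{BH24,BHZ25}. Subcritical projection theorems for irreducible representations are due to B\'enard--He \cite{BH25} and Lin \cite{Lin25}; we give a short proof of the entropy version that we need. The averaging over scales is in the spirit of Hochman--Shmerkin \cite{HS12}. The deduction of Diophantine statements from equidistribution is taken from \cite{KL23,BHZ25}.

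\medskip
\noindent{\bf Structure of the paper.} Section~\ref{sec:not} fixes conventions. Section~\ref{sec:tri} collects estimates on random matrix products. Section~\ref{sec:path} defines the interpolating process and proves its recurrence. Section~\ref{sec:boot} shows that it reaches and keeps high dimension. Theorems~\ref{thm:dyn} and~\ref{thm:main} are proved in Sections~\ref{sec:eq} and~\ref{sec:khin}.

\section{Notations}\label{sec:not}

We fix $\mu$ and an admissible point $z$. Constants may depend on both. We write $\kg$ for the Lie algebra of $G$, $D$ for its dimension, and $N$ for the group of upper triangular unipotent matrices.

\medskip
\noindent{\bf Metric and cells.} The group $G$ carries a right-invariant Riemannian metric and $X$ the quotient metric. The injectivity radius at $y$ is $\inj(y)$. For $r\geq1$, the \emph{cells of level $r$} in $X$ are the Voronoi cells of a maximal $e^{-r}$-separated set. A cell of level $r$ meets $O(e^{D(r'-r)})$ cells of level $r'\geq r$. For large $r$, a cell of level $r$ which meets $\{\inj\geq e^{-r/2}\}$ has measure $\gg e^{-Dr}$. In a vector space with a given basis, the cells of level $r$ are the dyadic cubes whose side is closest to $e^{-r}$. In both settings, $(Y)_r$ denotes the cell of level $r$ containing $Y$.

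\medskip
\noindent{\bf Sobolev norms.} The derivatives in $\cS(f)$ are taken along the action of $G$, so $\cS(f\circ g)\ll\|g\|^{O(1)}\cS(f)$. We use exponential mixing and the equidistribution of horospheres \cite{KM96}: for some $c>0$,
\begin{align}
\Bigl|\int_Xf(gy)f(y)\,dm_X(y)\Bigr|&\ll\|g\|^{-c}\cS(f)^2\quad\text{if }m_X(f)=0,\label{eq:mix}\\
\Bigl|\int_{[0,1]^d}f(a_tu(x)y)\,dx-m_X(f)\Bigr|&\ll\inj(y)^{-1}e^{-ct}\cS(f).\label{eq:horo}
\end{align}
In this form, \eqref{eq:horo} is a special case of \cite[Theorem 1.2]{BHZ25}. Testing against bump functions gives the following: if a probability measure $m$ satisfies $|m(f)-m_X(f)|\leq e^{-T}\cS(f)$ for all $f$, then
\begin{equation}\label{eq:balls}
m(B)\ll e^{-Dr}\quad\text{for every ball $B$ of radius $O(e^{-r})$, when }r\leq T/(D+l).
\end{equation}

\medskip
\noindent{\bf Asymptotic conventions.} The parameter $t$ tends to infinity along a sequence, and we pass to subsequences freely. A \emph{length} is a fixed positive multiple of $t$. It is \emph{small} if the multiple is below a suitable constant. Lengths used as times are rounded to integers, which only introduces bounded factors.

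An event $E=E_t$ is \emph{rare} if $\bP(E)\leq e^{-ct}$ for some $c>0$ and all large $t$. It is \emph{frequent} if $\bP(E)\geq e^{-o(t)}$. An event which is not rare is frequent along a subsequence. A random number, vector or matrix $g$ is \emph{tame} if $\{\|g\|>e^{\eps t}\}$ is rare for every $\eps>0$.

Each argument involves finitely many lengths, chosen before $t\to\infty$. It therefore involves finitely many rare events, tame variables, and variables taking boundedly many values. Any frequent event contains a frequent event $E$ which avoids these rare events, on which these tame variables are uniformly $e^{o(t)}$, and on which the variables of the last kind are constant. We call such an $E$ \emph{prepared}.

\medskip
\noindent{\bf Entropy.} Given a prepared event $E$, we set $\bQ=\bP(\,\cdot\mid E)$ and write $H$ for Shannon entropy under $\bQ$. The relative entropy $\KL(\bQ\,\|\,\bP)=-\log\bP(E)$ is $o(t)$. We recall that for any two probability measures and any event $A$,
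\begin{equation}\label{eq:KL}
P(A)\leq\frac{\KL(P\,\|\,P')+\log2}{-\log P'(A)}.
\end{equation}

\section{Triangular form and regularity of the random walk}\label{sec:tri}

This section records the estimates on random products used later. They all follow from large deviations and from the H\"older regularity of stationary measures.

Let $h_1,h_2,\dots$ be independent with law $\check\mu$. Their Lyapunov exponents are distinct, $\lambda_1>\dots>\lambda_{d+1}$ \cite[Theorem 10.9]{BQ16}, and we put $\lambda=\diag(\lambda_j)$. Let $k_0\in\SO(d+1)$ be independent of the $h_j$, and such that the line $\R k_0e_1$ has the $\check\mu$-stationary law. Let $\cF_p$ be the $\sigma$-algebra generated by $k_0,h_1,\dots,h_p$. For $p\leq q$ we write the Iwasawa decompositions
\[
h_p\cdots h_1k_0=k_p\Delta_pn_p,\qquad h_q\cdots h_{p+1}k_p=k_q\Delta_{p,q}n_{p,q},
\]
whose factors are orthogonal, positive diagonal, and in $N$. Given $\cF_p$, the pair $(\Delta_{p,q},n_{p,q})$ is distributed like $(\Delta_{q-p},n_{q-p})$ for the initial frame $k_p$.

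In an irreducible representation of $G$, each flag determines a highest weight line $\R w$. If the flag has the stationary law of $\mu$ or of $\check\mu$, Guivarc'h's theorem \cite[Theorem 14.1]{BQ16} gives, for all non-zero linear forms $\varphi$,
\begin{equation}\label{eq:guiv}
\bP\bigl(|\varphi(w)|\leq\rho\|\varphi\|\|w\|\bigr)\ll\rho^\alpha.
\end{equation}
Here $\alpha>0$ and the implied constant depend on the representation. Below, $\alpha$ denotes a small positive constant which we decrease finitely many times.

\begin{lemma}[Regularity]\label{lem:reg}
The following hold conditionally on $k_0$, uniformly in $k_0$.
\begin{enumerate}
\item[(i)] For each $\eps>0$, $\bP(\|\log\Delta_p-p\lambda\|>\eps p)$ decays exponentially in $p$.
\item[(ii)] The $n_p$ converge to some $n_\infty$, and $\bP(\|n_\infty n_p^{-1}-\Id\|>e^{-\alpha p})\ll e^{-\alpha p}$. The line $\R k_0n_\infty^{-1}e_{d+1}$ has law $\nu$.
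\item[(iii)] For each $m$ there is $\alpha_m>0$ such that for $p\leq\infty$, $\rho\geq e^{-p}$, and every non-zero polynomial $P$ on $N$ of degree at most $m$,
\[
\bP(\|n_p\|\geq\rho^{-1})+\bP(|P(n_p)|\leq\rho\|P\|)\ll_m\rho^{\alpha_m}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) is the large deviation estimate for the Iwasawa cocycle \cite[Theorem 13.11]{BQ16}. We have $n_{p+1}n_p^{-1}=\Delta_p^{-1}n_{p,p+1}\Delta_p$. By (i) and the moment assumption, this matrix is exponentially close to $\Id$ outside an event of exponentially small probability. This gives the convergence in (ii) and its rate.

Let $\xi$ be the image under $k_0n_\infty^{-1}$ of the flag defined by $e_{d+1},e_d,\dots,e_1$. The matrices $h_1^{-1}\cdots h_p^{-1}=k_0n_p^{-1}\Delta_p^{-1}k_p^{-1}$ push the rotation-invariant measure on flags towards $\delta_\xi$. Hence $\xi$ is the Furstenberg boundary point of the sequence $(h_j^{-1})$, and its law is $\mu$-stationary. This completes (ii).

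The entries of $n_\infty^{-1}$ are ratios of Pl\"ucker coordinates of $k_0^{-1}\xi$. Clearing denominators, we get $P(n_\infty)=\varphi_P(w)/\varphi_1(w)$. Here $w$ is a unit highest weight vector attached to $k_0^{-1}\xi$ in an irreducible representation depending only on $m$, and $P\mapsto\varphi_P$ is an injective linear map into linear forms. If $|P(n_\infty)|\leq\rho\|P\|$, then $|\varphi_P(w)|\ll\rho\|\varphi_P\|$. If $\|n_\infty\|\geq\rho^{-1}$, then $|\varphi_1(w)|\ll\rho$. So \eqref{eq:guiv} proves (iii) for $p=\infty$. Item (ii) transfers the bound to finite $p$ when $\rho\geq e^{-cp}$, for a small $c=c(m)$. Decreasing $\alpha_m$ covers all $\rho\geq e^{-p}$.
\end{proof}

The next lemma describes how the frame $k_p$ depends on the distant past.

\begin{lemma}[Loss of memory]\label{lem:forget}
Suppose that $p-q$ is a length, and write the Iwasawa decomposition $h_p\cdots h_{q+1}=\bar k\bar\Delta\bar n$. Outside a rare event, $\bar nk_q=wB$ with $B$ upper triangular and $w$ lower triangular, unipotent and tame. Moreover
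\[
k_p=\bar k\,w'B',\qquad w'=\bar\Delta w\bar\Delta^{-1}=\Id+O(e^{-\alpha(p-q)}),\qquad B'=\varsigma+O(e^{-\alpha(p-q)}),
\]
where $B'$ is upper triangular and $\varsigma$ is diagonal with entries $\pm1$.
\end{lemma}

\begin{proof}
For each rotation $k$, the leading principal minors of $nk$ are non-zero polynomials in $n\in N$, because the $N$-orbit of the flag opposite to the standard one is Zariski open. By compactness their norms are bounded below. Since $\bar n$ is independent of $k_q$, Lemma~\ref{lem:reg}(iii) shows that $w$ exists and is tame. The estimate on $w'$ follows from Lemma~\ref{lem:reg}(i). Finally $k_p\Delta_{q,p}n_{q,p}=\bar kw'\bar\Delta B$, so $B'=w'^{-1}\bar k^{-1}k_p$ is upper triangular. It is also close to a rotation, hence close to a matrix of signs.
\end{proof}

\section{The interpolating process and its recurrence}\label{sec:path}

We construct a process which starts as the random walk and ends near $a_tu(x)z$. We then show that it stays out of the cusp at exponential scales.

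\subsection{The path}
For $1\leq i\leq d$, let $G_i\simeq\SL_{d+2-i}(\R)$ be the subgroup acting on the coordinates $i,\dots,d+1$. Let $\lambda^{(i)}$ be the orthogonal projection of $\lambda$ to the Lie algebra of $G_i$. Set $\theta_0=0$ and
\[
\theta_i=\Bigl(\sum_{j>i}(\lambda_i-\lambda_j)\Bigr)^{-1},\qquad\text{so that}\quad0<\theta_1<\dots<\theta_d=\frac1{\lambda_d-\lambda_{d+1}}.
\]
The interval $[\theta_{i-1}t,\theta_it]$ is called \emph{phase $i$}. Let $\beta$ be the continuous path of diagonal matrices with $\beta(0)=0$ and derivative $\lambda^{(i)}$ in phase $i$. Then
\begin{equation}\label{eq:end}
e^{\beta(\theta_dt)}=a_t.
\end{equation}
Indeed, $\beta_i-\beta_{i+1}$ has slope $\lambda_i-\lambda_{i+1}$ up to time $\theta_it$. For $i=d$ its final value is thus $t$. For $i<d$, it has slope $-1/((d+1-i)\theta_{i+1})$ in phase $i+1$ and is constant afterwards. Its final value is $0$, because $\theta_i^{-1}-\theta_{i+1}^{-1}=(d+1-i)(\lambda_i-\lambda_{i+1})$.

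Put $c_p=e^{\beta(p)-p\lambda}$. The same computation gives
\begin{equation}\label{eq:cp}
\frac{(c_p)_i}{(c_p)_{i+1}}=1\ \text{ for }p\leq\theta_it,\qquad
\frac{(c_p)_i}{(c_p)_{i+1}}\leq e^{-(\lambda_i-\lambda_{i+1})(p-\theta_it)}\ \text{ for }p\geq\theta_it.
\end{equation}
The \emph{interpolating process} is
\[
Y_p=c_pk_p^{-1}z_p=c_p\Delta_pn_pk_0^{-1}z,\qquad\text{where }z_p=h_p\cdots h_1z,\quad0\leq p\leq\theta_dt.
\]
It satisfies $Y_q=S_{p,q}Y_p$ with
\begin{equation}\label{eq:step}
S_{p,q}=\bigl(e^{-(q-p)\lambda}\Delta_{p,q}\bigr)\,e^{\beta(q)-\beta(p)}\,\bigl(c_pn_{p,q}c_p^{-1}\bigr).
\end{equation}

Let $A$ be a large integer depending only on $\lambda$, and let $\tau$ be a small length. A step $[p,p+\tau]$ is \emph{regular} if it lies in $[\theta_{i-1}t+A\tau,\theta_it]$ for some $i$. In that case let $v\in N\cap G_i$ be the lower right block of $n_{p,p+\tau}$. By \eqref{eq:cp}, conjugation by $c_p$ fixes this block and multiplies the other off-diagonal entries by at most $e^{-\alpha A\tau}$. Hence, for a regular step,
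\begin{equation}\label{eq:regular}
S_{p,p+\tau}=\Theta\,e^{\tau\lambda^{(i)}}v\qquad\text{with $\Theta$ and $v$ tame.}
\end{equation}
Any subinterval of $[0,\theta_dt]$ can be cut into regular steps and $O(1)$ other steps of length $O(\tau)$. Outside a rare event, $\log\|S_{p,q}\|=O(\tau)$ for all these steps.

\subsection{Recurrence}

\begin{proposition}[Recurrence]\label{prop:rec}
For every length $p\leq\theta_dt$, the variable $\inj(Y_p)^{-1}$ is tame.
\end{proposition}

\begin{proof}
We use a logarithmic variant of the height functions of \cite{EMM98,BQ12}. Cut $[0,p]$ into steps as above. Choose $B=O(\tau)$ such that, outside a rare event, all exterior powers of the steps and of their inverses have norm at most $e^{B/2}$. For $y\in X$ and $0\leq k\leq d+1$, let $\ell_k(y)$ be the least logarithmic covolume of a subgroup of $y$ of rank $k$. Let $w_k\in\bigwedge^k\R^{d+1}$ represent a minimizer. Put
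\[
\phi(y)=\min_k\bigl(\ell_k(y)+Bk(d+1-k)\bigr).
\]
We claim that each step $S$ satisfies
\begin{equation}\label{eq:phi}
\phi(Sy)\geq\phi(y)+\min_k\log\frac{\|Sw_k\|}{\|w_k\|}.
\end{equation}
Let $\phi(Sy)$ be attained by the image of a primitive subgroup $\Lambda\subseteq y$ of rank $k$. If $w_k$ represents $\Lambda$, the claim is clear. Otherwise the two subgroups have intersection and sum of ranks $k-j$ and $k+j$, with $j\geq1$. Submodularity of the logarithmic covolume gives
\[
\ell_{k-j}(y)+\ell_{k+j}(y)\leq2\log\operatorname{covol}\Lambda\leq2\ell_k(Sy)+B.
\]
Therefore $2\phi(y)\leq2\phi(Sy)+B-2Bj^2<2\phi(Sy)$. This proves \eqref{eq:phi}, since the minimum there is at most $0$.

Now consider a regular step in phase $i$. Let $\Pi$ be the projection of $\bigwedge^k\R^{d+1}$ onto the non-negative eigenspaces of $\lambda^{(i)}$. For $w\neq0$, the span of $(N\cap G_i)w$ contains a non-zero vector fixed by $N\cap G_i$. Such a vector is a sum of highest weight vectors, so $\Pi$ fixes it. Thus the polynomial map $v\mapsto\Pi vw$ has norm $\gg\|w\|$. The vectors $w_k$ are known at the start of the step. By \eqref{eq:regular} and Lemma~\ref{lem:reg}(iii), each $\|w_k\|/\|Sw_k\|$ is tame.

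The $O(1)$ other steps decrease $\phi$ by $O(\tau)$ each. So $\ell_1(Y_p)\geq-O(\tau)$ outside a rare event. The length $\tau$ is arbitrarily small and $\inj(y)\gg e^{(d+1)\ell_1(y)}$, which gives the result.
\end{proof}

\subsection{Removing the distant past}\label{sec:bar}
Fix a constant $0<\eps_0<\frac1{10}\min_i(\theta_i-\theta_{i-1})$. In case (B), take it small enough for Lemma~\ref{lem:B} below. Set
\[
p_0=(\theta_1-\eps_0)t,\qquad\kappa=\alpha\eps_0,\qquad\cD_p=\sigma(h_{p_0+1},\dots,h_p).
\]
For $p\geq\theta_1t$, Lemma~\ref{lem:forget} with $q=p_0$ gives $k_p=\bar k_p+O(e^{-\kappa t})$, where $\bar k_p=\bar k\varsigma$. On a prepared event $\varsigma$ is constant. Using this constant value, we regard $\bar k_p$ as a $\cD_p$-measurable rotation.

Define $\bar S_{p,q}$, $\bar\Theta$ and $\bar v$ by \eqref{eq:step} and \eqref{eq:regular}, with $\bar k_p$ in place of $k_p$. They are $\cD_q$-measurable and obey the same estimates. For a step of length $O(\tau)$, the Iwasawa factors are $e^{O(\tau)}$-Lipschitz in the frame, and conjugation by $c_p$ does not enlarge upper triangular entries. So on a prepared event
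\begin{equation}\label{eq:bar}
\dist(Y_q,\bar S_{p,q}Y_p)\leq e^{-\kappa t/2}.
\end{equation}
All levels used from now on are smaller than $\kappa t/4$, so this error affects entropies by $O(1)$.

\section{Dimensional bootstrap}\label{sec:boot}

The goal of this section is to show that, near the end of the path, the law of $Y_p$ given $\cD_p$ has almost full dimension.

\begin{proposition}[High dimension]\label{prop:high}
Let $\eta>0$, let $r$ be a length which is small enough in terms of $\eta$, and let $p\in[\theta_dt-r,\theta_dt]$ be a length. If $\cB$ is a $\cD_p$-measurable union of at most $e^{(D-\eta)r}$ cells of level $r$, then $\{Y_p\in\cB\}$ is rare.
\end{proposition}

We argue by conditioning on a prepared event. This is what turns entropy estimates into exponential bounds on probabilities.

\subsection{Projection inequalities}
Conditioning makes the steps slightly dependent on the current position, so we work in the following setting. Let $\cC$ be a $\sigma$-algebra, $\zeta$ a random variable, and $\pi$ a reference law for $\zeta$. Let $v\in N\cap G_i$ be determined by $\cC$ and $\zeta$. When $\zeta$ has law $\pi$, we assume that $v$ satisfies the bounds of Lemma~\ref{lem:reg}(iii) for $\rho\geq e^{-\sigma}$, where $\sigma$ is a length. Let $Z$ be a random vector in a $G_i$-module $W$, at bounded distance from a $\cC$-measurable vector. We assume
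\begin{equation}\label{eq:indep}
\bE_{\bQ}\,\KL\bigl(\bQ(\zeta\in\cdot\mid\cC,Z)\,\big\|\,\pi\bigr)=o(t).
\end{equation}
In particular, the mutual information of $\zeta$ and $Z$ given $\cC$ is $o(t)$. Finally, $\Pi$ denotes the projection onto the eigenspaces of $\lambda^{(i)}$ whose eigenvalue is at least some given number.

\begin{lemma}[Subcritical projection]\label{lem:sub}
If $W$ is irreducible, then
\[
H\bigl((\Pi vZ)_\sigma\mid\cC,\zeta\bigr)\geq\frac{\rk\Pi}{\dim W}\,H\bigl((Z)_\sigma\mid\cC\bigr)-o(t).
\]
\end{lemma}

\begin{proof}
To each word $\omega\in\{+,-\}^k$ we attach a subspace $U^\omega$ depending rationally on $2^k$ elements of $N\cap G_i$. For the empty word, $U^\varnothing(v)=v^{-1}\ker\Pi$. Then
\[
U^{\omega+}(\mathbf v,\mathbf v')=U^\omega(\mathbf v)+U^\omega(\mathbf v'),\qquad
U^{\omega-}(\mathbf v,\mathbf v')=U^\omega(\mathbf v)\cap U^\omega(\mathbf v').
\]
If the letters of $\omega$ are chosen at random, the generic dimension of $U^\omega$ is a bounded integer-valued martingale. It moves at the next letter unless $U^\omega$ is a constant map. In that case $U^\omega$ is $G_i$-invariant, because the construction is equivariant and $(N\cap G_i)\ker\Pi$ is Zariski-dense in $G_i\ker\Pi$. So the martingale is absorbed at $0$ or $\dim W$. Hence the proportion of words of length $k$ with $U^\omega=0$ tends to $\rk\Pi/\dim W$.

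Fix $k$. Let $\zeta_1,\dots,\zeta_{2^k}$ be copies of $\zeta$ which are conditionally independent given $(\cC,Z)$, and let $v_j$ be the corresponding matrices. The tuple $(\zeta_j)$ satisfies \eqref{eq:indep} with reference law $\pi^{\otimes2^k}$. Let $\cC'$ be generated by $\cC$ and the $\zeta_j$. For a $\cC'$-measurable subspace $U$, let $\mathsf h(U)$ be the entropy at level $\sigma$, given $\cC'$, of the orthogonal projection of $Z$ to $U^\perp$. Then $\mathsf h(0)\geq H((Z)_\sigma\mid\cC)-o(t)$.

For each pair $U,U'$ combined in the construction, choose a basis of $U\cap U'$ and complete it to bases of $U$ and $U'$, all with entries polynomial in $(v_j)$. Some maximal minor of the resulting basis of $U+U'$ is a non-zero polynomial. Apply Lemma~\ref{lem:reg}(iii) one variable at a time. Under $\pi^{\otimes2^k}$, the $v_j$ and the inverses of these minors are tame. By \eqref{eq:KL}, with probability $1-o(1)$ all the subspaces have their generic dimension and all these bases have condition number $e^{o(t)}$. The exceptional event contributes $o(t)$ to entropies.

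Outside that event, and up to $e^{o(t)}$ choices of a cell, the classes of $Z$ modulo $U$ and $U'$ together determine its class modulo $U\cap U'$. Each of them determines its class modulo $U+U'$. Therefore
\[
\mathsf h(U)+\mathsf h(U')\geq\mathsf h(U+U')+\mathsf h(U\cap U')-o(t).
\]
The two terms on the left are equal by symmetry. Iterating,
\[
H\bigl((\Pi vZ)_\sigma\mid\cC,\zeta\bigr)\geq\mathsf h(U^\varnothing)-o(t)\geq2^{-k}\sum_{|\omega|=k}\mathsf h(U^\omega)-o(t).
\]
Keep only the words with $U^\omega=0$. Since $k$ is arbitrary and $\mathsf h(0)=O(t)$, the lemma follows.
\end{proof}

For a strict gain we use the projection theorem of Bourgain \cite{Bou10}, in the form given by He \cite[Theorem 1]{He20}; see also \cite[\S7.2]{BHZ25}.

\begin{thm}[Bourgain, He]\label{thm:bourgain}
For each $c>0$ there is $\eps>0$ such that the following holds for small $\delta$. Let $\mathcal A$ be a $\delta$-separated subset of a fixed ball in $\R^d$, with $\delta^{-c}\leq|\mathcal A|\leq\delta^{-d+c}$. Let $e$ be a random unit vector. Suppose that for all $\rho\geq\delta$, all balls $B$ of radius $\rho$ and all unit vectors $w$,
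\[
|\mathcal A\cap B|\leq\delta^{-\eps}\rho^c|\mathcal A|,\qquad\bP(|\langle e,w\rangle|\leq\rho)\leq\delta^{-\eps}\rho^c.
\]
Then, outside a set of $e$ of probability $\delta^\eps$, the projection $\langle e,\mathcal A'\rangle$ of every $\mathcal A'\subseteq\mathcal A$ with $|\mathcal A'|\geq\delta^\eps|\mathcal A|$ meets at least $\delta^{-\eps}|\mathcal A|^{1/d}$ intervals of the $\delta$-grid.
\end{thm}

\begin{lemma}[Supercritical projection]\label{lem:sup}
Let $i=2$, let $W=\R^d$ be the standard module, and suppose $\rk\Pi=1$. Assume that there is an event $\Omega$ with $\bQ(\Omega)\to1$ such that
\begin{equation}\label{eq:frostman}
\bQ(\Omega\cap\{Z\in B\}\mid\cC)\leq e^{o(t)}\rho^\alpha\quad\text{for all balls $B$ of radius }\rho\geq e^{-\sigma}.
\end{equation}
For each $\eta\in(0,1)$ there is $\eps_1>0$, depending only on $\mu,\alpha,\eta$, with the following property. If $H((Z)_\sigma\mid\cC)\leq(d-\eta)\sigma$, then
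\[
H\bigl((\Pi vZ)_\sigma\mid\cC,\zeta\bigr)\geq\tfrac1dH\bigl((Z)_\sigma\mid\cC\bigr)+\eps_1\sigma-o(t).
\]
\end{lemma}

\begin{proof}
Let $\delta\asymp e^{-\sigma}$ be the side of the cells of level $\sigma$, which we identify with their centres. Work conditionally on $\cC$. Discard the cells in which $\Omega$ has relative probability less than $1/2$. For $0\leq j\leq d\sigma+t$, let $\mathcal A_j$ be the class of remaining cells with mass in $(e^{-j-1},e^{-j}]$. Discard also the cells in no class and the classes of mass less than $t^{-2}$. The total discarded probability is $o(1)$.

Call a remaining class \emph{good} if it has at most $e^{(d-\eta/2)\sigma}$ elements. By the bound on the entropy, the other remaining classes have probability at most $(d-\eta)/(d-\eta/2)+o(1)$. So the good classes have probability at least $\eta/(2d)$ for large $t$. The class of $Z$ has entropy $O(\log t)$, and we add it to $\cC$. This preserves \eqref{eq:indep}. Outside the good classes we use Lemma~\ref{lem:sub}, applied with $Z$ replaced by $0$ on the good classes.

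Let $\mathcal A$ be a good class. By \eqref{eq:frostman}, $|\mathcal A\cap B|\leq e^{o(t)}\rho^\alpha|\mathcal A|$, and in particular $|\mathcal A|\geq\delta^{-\alpha/2}$. The linear form $\Pi v$ is the first row of the block $v$. Let $e$ be this row, normalized. If $|\langle e,w\rangle|\leq\rho$, then $|\Pi vw|\leq\rho^{1/2}$ or $\|v\|\geq\rho^{-1/2}$. So under $\pi$ the vector $e$ is non-concentrated, and Theorem~\ref{thm:bourgain} applies with some $\eps=\eps(\mu,\alpha,\eta)$.

Call an interval of the $\delta$-grid \emph{heavy} if more than $\delta^\eps|\mathcal A|^{1-1/d}$ points of $\mathcal A$ project into it. There are fewer than $\delta^{-\eps}|\mathcal A|^{1/d}$ heavy intervals. So for non-exceptional $e$, fewer than $\delta^\eps|\mathcal A|$ points project into them. If $\zeta$ had law $\pi$ and were independent of $Z$, the cell of $Z$ would project into a heavy interval with probability $O(\delta^\eps)$. By \eqref{eq:indep} and \eqref{eq:KL}, this has $\bQ$-probability $o(1)$.

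Up to errors of mean $o(t)$, the entropy of $(Z)_\sigma$ given $\zeta$ on the class $\mathcal A$ is $\log|\mathcal A|$. After conditioning also on $(\Pi vZ)_\sigma$, it is at most $(1-1/d)\log|\mathcal A|-\eps\sigma$. So the projection has entropy at least $\frac1d\log|\mathcal A|+\eps\sigma$ there. The lemma follows with $\eps_1=\eps\eta/(2d)$.
\end{proof}

\subsection{Persistence of dimension}\label{sec:persist}
Let $E$ be a prepared event. For $p\geq\theta_1t$ and a small length $r$, define the entropy and the deficit
\[
F_p(r)=H\bigl((Y_p)_r\mid\cD_p\bigr),\qquad\mathsf d_p(r)=Dr-F_p(r).
\]
By Proposition~\ref{prop:rec} and cell counting,
\begin{equation}\label{eq:mono}
-O(1)\leq\mathsf d_p(r)\leq\mathsf d_p(r')+O(1)\qquad(r\leq r').
\end{equation}
Given a small length $R$ and a large integer $L$, put
\[
\tau=R/L,\qquad\sigma=R/L^2,\qquad I=\sigma\Z\cap[2R,3R),\qquad\Phi_p=L^{-2}\sum_{r\in I}F_p(r).
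\]
The set $I$ has $L^2$ elements. The point of the next lemma is that the loss $O(\sigma)$ is much smaller than the duration $\tau$ of the step.

\begin{lemma}[One step]\label{lem:step}
For a regular step $[p,p+\tau]$ with $p\geq\theta_1t$, we have $\Phi_{p+\tau}\geq\Phi_p-O(\sigma)$ for large $t$. The implied constant does not depend on $L$ or $R$.
\end{lemma}

\begin{proof}
Let the step lie in phase $i$. Decompose $\kg=W_1\oplus\dots\oplus W_J$ into irreducible $G_i$-modules, with bases of eigenvectors of $\lambda^{(i)}$. We may assume that all the eigenvalues $\chi$ satisfy $|\chi|<A-1$. Let $y$ be the centre of $(Y_p)_R$, and write
\[
Y_p=\exp(Z)y,\qquad Z=Z_1+\dots+Z_J,\qquad\|Z\|\ll e^{-R}.
\]
Let $\cC_0$ be generated by $\cD_p$ and $y$. For $r'\in\sigma\Z\cap[R,4R]$, let $\cC_{r',j}$ be generated by $\cC_0$, $(Z)_{r'}$ and $(Z_1)_{r'+\sigma},\dots,(Z_{j-1})_{r'+\sigma}$. Put
\[
\mathsf e_j(r')=H\bigl((Z_j)_{r'+\sigma}\mid\cC_{r',j}\bigr)=O(\sigma).
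\]
The exponential chart is bi-Lipschitz, and it is injective by Proposition~\ref{prop:rec}. So
\begin{equation}\label{eq:chain}
F_p(r'+\sigma)-F_p(r')=\sum_j\mathsf e_j(r')+O(1).
\end{equation}
Let $\zeta=(h_{p+1},\dots,h_{p+\tau})$ and $\pi=\check\mu^{\otimes\tau}$. Under $\bP$, the block $\zeta$ is independent of $\cF_p$. The chain rule and the convexity of relative entropy therefore give \eqref{eq:indep} whenever $\cC$ and $Z$ are $\cF_p$-measurable.

Fix $r\in I$ and put $g=e^{\tau\lambda^{(i)}}\bar v$. By \eqref{eq:bar}, we may replace $Y_{p+\tau}$ by $\bar\Theta\exp(\Ad(g)Z)gy$. Given $\cD_p$ and $\zeta$, its cell of level $r$ determines, up to $e^{o(t)}$ choices, the point $y$, the cell $(Z)_{r-A\tau}$, and the $\chi$-component of $\Ad(\bar v)Z$ at level $r+\tau\chi$ for each $\chi$. In particular it determines in this sense the cells
\[
\xi_{r',j}=\bigl(\Pi_{r',j}\Ad(\bar v)Z_j\bigr)_{r'+\sigma},\qquad r'\in\sigma\Z\cap[r-A\tau,r+A\tau),
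\]
where $\Pi_{r',j}$ projects $W_j$ onto the eigenspaces with $r+\tau\chi\geq r'+\sigma$.

Reveal these cells in the lexicographic order of $(r',j)$. Those preceding $\xi_{r',j}$ are determined by $\cC_{r',j}$ and $\zeta$ up to $e^{o(t)}$ choices. Hence
\begin{equation}\label{eq:reveal}
F_{p+\tau}(r)\geq F_p(r-A\tau)+\sum_{r',j}H(\xi_{r',j}\mid\cC_{r',j},\zeta)-o(t).
\end{equation}
Apply Lemma~\ref{lem:sub} to $e^{r'}Z_j$ in each term, and subtract $F_p(r)$ using \eqref{eq:chain}. We get
\[
F_{p+\tau}(r)-F_p(r)\geq\sum_{r',j}K_j(r'-r)\,\mathsf e_j(r')-o(t),
\]
where, counting the eigenvalues on $W_j$ with multiplicity,
\[
K_j(x)=\frac{|\{\chi:\tau\chi\geq x+\sigma\}|}{\dim W_j}-\mathbf 1_{x<0}.
\]
The kernel $K_j$ is bounded by $1$ and vanishes for $|x|>A\tau$. The eigenvalues on $W_j$ sum to zero, because $G_i$ is semisimple. Therefore
\[
\sum_{x\in\sigma\Z}K_j(x)=\frac1{\dim W_j}\sum_\chi\lfloor L\chi\rfloor\geq-1.
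\]
Now sum over $r\in I$. Each $r'\in I$ at distance more than $A\tau$ from the ends of $I$ contributes at least $-O(\sigma)$. There are $O(L)$ other relevant values of $r'$, each contributing at least $-O(L\sigma)$. The total is at least $-O(L^2\sigma)$, as required.
\end{proof}

\begin{proposition}[Persistence]\label{prop:persist}
Let $\theta_1t\leq p\leq q\leq\theta_dt$ be lengths, let $r$ be a small length, and let $\eps>0$. On a prepared event, for large $t$,
\[
\mathsf d_q(r)\leq\mathsf d_p(3r/2)+\eps t.
\]
\end{proposition}

\begin{proof}
Take $R=r/2$ and cut $[p,q]$ into steps. There are $O(t/\tau)$ regular steps. By Lemma~\ref{lem:step}, together they decrease $\Phi$ by $O(t\sigma/\tau)=O(t/L)$. Each of the $O(1)$ other steps distorts distances by $e^{O(\tau)}$, and conditioning on its letters costs $o(t)$. By \eqref{eq:bar}, it decreases $\Phi$ by $O(\tau)$. Thus $\Phi_q\geq\Phi_p-O(t/L)$. Take $L$ large and use \eqref{eq:mono}, noting that $I\subseteq[r,3r/2]$.
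\end{proof}

It remains to find one time at which the deficit is small. In case (B), the end of the first phase will do.

\begin{lemma}\label{lem:B}
In case (B), $\mathsf d_{\theta_1t}(r)=o(t)$ for every small length $r$.
\end{lemma}

\begin{proof}
Let $p=\theta_1t$, so that $c_p=\Id$. On $E$, the point $Y_p$ is within $O(e^{-\kappa t})$ of $gz_{p_0}$, where $g=\bar k_p^{-1}h_p\cdots h_{p_0+1}$ is $\cD_p$-measurable and $\|g\|\leq e^{O(\eps_0t)}$. Under $\bP$, the point $z_{p_0}$ is independent of $\cD_p$. By (B), the conditional law of $gz_{p_0}$ is equidistributed with error $e^{-cp_0+O(\eps_0t)}\cS(f)$. We choose $\eps_0$ so that this is exponentially small. By \eqref{eq:balls}, each cell of level $r$ then has conditional $\bP$-probability $O(e^{-Dr})$. Hence $F_p(r)\geq Dr-\KL(\bQ\,\|\,\bP)-O(1)$.
\end{proof}

\subsection{Positive dimension from a finite orbit}
We now assume (A) and work in phase $2$. Put
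\[
b_s=\diag\bigl(e^{-\frac{ds}{d+1}},e^{\frac s{d+1}},\dots,e^{\frac s{d+1}}\bigr),\qquad
u^\flat(V)=\begin{pmatrix}1&0\\V&\Id_d\end{pmatrix}\quad(V\in\R^d).
\]
These groups are conjugate to $(a_s)$ and $u(\R^d)$, so \eqref{eq:horo} applies to them. In phase $2$,
\[
c_p=b_{s(p)},\qquad s(p)=(\lambda_1-\lambda_2)\frac{\theta_2(p-\theta_1t)}{\theta_2-\theta_1}.
\]
Let $T$ be the middle third of phase $2$. For $p\in T$ and a length $s\leq3R$, the point $b_{-s}Y_p$ belongs to the interpolating process with $t$ replaced by $t+O(R)$. Thus Proposition~\ref{prop:rec} applies to it. Likewise, Lemma~\ref{lem:step} and its proof apply to
\[
Y'_p=b_{-5R/2}Y_p\qquad(p\in T).
\]
From now on, $\Phi_p$, $y$, $Z$, $\cC_{r,j}$ and $\mathsf e_j$ refer to $Y'_p$, while $\mathsf d_p$ still refers to $Y_p$. We take for $W_J$ the Lie algebra of $u^\flat(\R^d)$, which is the standard module of $G_2$. We choose the other $W_j$ to span the Lie algebra of the stabilizer of $\R e_1$.

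\begin{lemma}[Positive dimension]\label{lem:source}
For $p\in T$ and $r\in I$, the vector $e^rZ_J$ satisfies \eqref{eq:frostman} with $\cC=\cC_{r,J}$, for some $\alpha>0$ depending only on $\mu$.
\end{lemma}

\begin{proof}
Put $s=s(p)-5R/2>0$, and define $q$ by $(\lambda_1-\lambda_2)(p-q)=s+r$. Then
\[
q=\theta_1\frac{\theta_2t-p}{\theta_2-\theta_1}+O(R)\in\Bigl[\frac{\theta_1t}4,\frac{3\theta_1t}4\Bigr].
\]
So $q<p_0$, and $\cG=\sigma(h_{q+1},\dots,h_p)$ contains $\cD_p$. With the notation of Lemma~\ref{lem:forget},
\[
Y'_p=(b_sB'^{-1}b_{-s})(b_sw'^{-1}b_{-s})\,b_s\bar\Delta\bar n\,z_q.
\]
The orbit of $z$ is finite, so both $z_q$ and $\varsigma$ are constant on the prepared event $E$. Hence $\bar Y=\varsigma b_s\bar\Delta\bar nz_q$ agrees on $E$ with a $\cG$-measurable point. Conjugation by $b_s$ enlarges only the entries of the first column below the diagonal. Therefore, on $E$,
\[
\dist\bigl(Y'_p,u^\flat(V)\bar Y\bigr)\ll e^{-\kappa t},\qquad V_j=\pm e^s\,\frac{\bar\Delta_j}{\bar\Delta_1}\,w_{j1}\quad(2\leq j\leq d+1).
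\]
By the choice of $q$, we have $\|V\|\leq e^{-r+o(t)}$. Moreover, $V_2$ is the product of $w_{21}$ and a $\cG$-measurable factor of size $e^{-r+o(t)}$.

The number $w_{21}$ is the ratio of the second to the first coordinate of $\bar nk_qe_1$. The line $\R k_qe_1$ is independent of $\cG$ and has the $\check\mu$-stationary law. So where $\|\bar n\|=e^{o(t)}$, the bound \eqref{eq:guiv} gives
\begin{equation}\label{eq:w21}
\bP(|w_{21}-x|\leq\rho\mid\cG)\leq e^{o(t)}\rho^\alpha\qquad(x\in\R,\ \rho>0).
\end{equation}

Write $\bar Y=\exp(\bar Z)y$. By the Campbell--Hausdorff formula,
\[
Z=\bar Z+V+O(e^{-R-r+o(t)}),\qquad V\in W_J,
\]
and the error is smaller than $e^{-r-\sigma}$. Consequently, given $\cG$, the variable
\[
\xi=\bigl(y,(Z)_r,(Z_1)_{r+\sigma},\dots,(Z_{J-1})_{r+\sigma}\bigr)
\]
takes at most $M=e^{o(t)}$ values on $E$. Let $\Omega$ be the event that its value $\xi_0$ satisfies $\bP(E\cap\{\xi=\xi_0\}\mid\cG)\geq\bP(E)/(tM)$. Then $\bQ(\Omega)\geq1-1/t$.

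Given $(\cG,\xi)$, the vector $\bar Z$ is known. So confining $e^rZ_J$ to a ball $B$ of radius $\rho\geq e^{-\sigma}$ confines $w_{21}$ to an interval of length $e^{o(t)}\rho$. On $\Omega$, the bound \eqref{eq:w21} thus yields
\[
\bQ(e^rZ_J\in B\mid\cG,\xi)\leq\frac{tM}{\bP(E)}\,e^{o(t)}\rho^\alpha=e^{o(t)}\rho^\alpha.
\]
Since $\cC_{r,J}$ is generated by $\cD_p\subseteq\cG$ and $\xi$, averaging gives \eqref{eq:frostman}.
\end{proof}

\subsection{Dimension increment and bootstrap}

\begin{lemma}\label{lem:A}
Assume (A). There is $c_1>0$ with the following property. For each $\eta\in(0,1)$, each length $R$ which is small enough in terms of $\eta$, and each prepared event, there is a length $p\in T$ such that
\[
\mathsf d_p(c_1R)\leq(d+1)\eta R+O(1).
\]
It belongs to a finite list depending only on $\eta$ and $R$.
\end{lemma}

\begin{proof}
Fill $T$ with consecutive steps of length $\tau=R/L$. They are all regular. Call a step \emph{deficient} if $\mathsf e_J(r')\leq(d-\eta)\sigma$ for at least $\eta L^2$ levels $r'\in I$.

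Consider a deficient step. For $L$ large, at least $\eta L^2/2$ of these levels are at distance more than $A\tau$ from the ends of $I$. For each of them, $\Pi_{r',J}$ has rank one for at least $(\lambda_2-\lambda_3)L/2$ values of $r\in I$. In the corresponding terms of \eqref{eq:reveal}, Lemma~\ref{lem:source} lets us use Lemma~\ref{lem:sup} in place of Lemma~\ref{lem:sub}. This gains $\eps_1\sigma$ each time. Therefore
\[
\Phi_{p+\tau}-\Phi_p\geq\tfrac14(\lambda_2-\lambda_3)\eta\eps_1\tau-O(\tau/L)\geq\eps_2\tau,
\]
where $\eps_2>0$ depends only on $\mu$ and $\eta$, provided $L$ is large in terms of $\eta$. On the other hand, $0\leq\Phi_p\leq3DR+O(1)$. So if $3DR<\eps_2|T|/2$, some step $[p,p+\tau]$ is not deficient.

Fix this step, and let $\cC_1$ be generated by $\cC_0$ and $(Z)_{2R}$. By the chain rule,
\begin{equation}\label{eq:bowen}
H\bigl((Z_J)_{3R}\mid\cC_1\bigr)\geq\sum_{r'\in I}\mathsf e_J(r')\geq(1-\eta)(d-\eta)R\geq dR-(d+1)\eta R.
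\end{equation}
Let $Z^0$ be the centre of $(Z)_{2R}$ and put $y_1=\exp(Z^0)y$. We can write
\[
Y'_p=g\,u^\flat\bigl(Z_J-Z^0_J+O(e^{-3R})\bigr)y_1,
\]
where $g=\Id+O(e^{-2R})$ stabilizes $\R e_1$. Conjugation by $b_{5R/2}$ does not enlarge $g-\Id$. Hence, for every $V$ in the cell $(Z_J)_{3R}$, the point $Y_p=b_{5R/2}Y'_p$ is within $O(e^{-R/2})$ of
\begin{equation}\label{eq:plaque}
b_{R/2}\,u^\flat\bigl(e^{2R}(V-Z_J^0)\bigr)\,b_{2R}y_1.
\end{equation}
The point $b_{2R}y_1$ is at bounded distance from $b_{-R/2}Y_p$, so its injectivity radius is $e^{-o(t)}$.

Now let $V$ be uniformly distributed in the cell $(Z_J)_{2R}$. By \eqref{eq:horo} and \eqref{eq:balls}, there is $c_1\in(0,1/2)$ such that the point \eqref{eq:plaque} lies in any given ball of radius $O(e^{-c_1R})$ with probability $O(e^{-Dc_1R})$. So, given $\cC_1$, each value of $(Y_p)_{c_1R}$ is compatible with $O(e^{dR-Dc_1R})$ values of $(Z_J)_{3R}$. With \eqref{eq:bowen}, this gives
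\[
H\bigl((Y_p)_{c_1R}\mid\cC_1\bigr)\geq Dc_1R-(d+1)\eta R-O(1).
\]
The lemma follows because $\cD_p\subseteq\cC_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:high}]
Suppose that $\{Y_p\in\cB\}$ is not rare. Along a subsequence it contains an event prepared for all the finitely many steps and levels used below. On it, $\mathsf d_p(r)\geq\eta r$.

There is an earlier time $p'\geq\theta_1t$ with $\mathsf d_{p'}(3r/2)\leq\eta r/3$ for large $t$. In case (B) this is Lemma~\ref{lem:B}. In case (A) it is Lemma~\ref{lem:A}, with $R=3r/(2c_1)$ and with $\eta$ replaced by $c_1\eta/(5(d+1))$. Proposition~\ref{prop:persist}, with $\eps t=\eta r/3$, then gives $\mathsf d_p(r)\leq2\eta r/3$. This is a contradiction.
\end{proof}

\section{From high dimension to equidistribution}\label{sec:eq}

We now prove Theorem~\ref{thm:dyn}, together with the double equidistribution needed for the divergent case. Both come from the fact that the last letters of the walk are enough to equidistribute the translate.

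Define $x,x_p\in\R^d$ by $[x:1]=\R k_0n_\infty^{-1}e_{d+1}$ and $[x_p:1]=\R k_0n_p^{-1}e_{d+1}$. The vector $x$ has law $\nu$, and it is tame by \eqref{eq:guiv}. The vector $x_p$ is $\cF_p$-measurable. We have
\begin{equation}\label{eq:ninf}
n_\infty=\Delta_p^{-1}n_{p,\infty}\Delta_pn_p.
\end{equation}
By Lemma~\ref{lem:reg}, it follows that for each length $p$ and each $\eps>0$, outside a rare event, $x_p$ is well defined and
\begin{equation}\label{eq:xp}
\|x-x_p\|\leq e^{-p/\theta_d+\eps t}.
\end{equation}

\begin{proposition}[Conditional equidistribution]\label{prop:cond}
For each $\eta\in(0,1)$ there is $c>0$ such that for all $t\geq0$ and all $f$ with $m_X(f)=0$,
\[
\bE\,\Bigl|\bE\bigl[f(a_tu(x)z)\mid\cF_{\lfloor(1-\eta)\theta_dt\rfloor}\bigr]\Bigr|\ll_\eta\cS(f)e^{-ct}.
\]
\end{proposition}

\begin{proof}
Otherwise there are $t\to\infty$ and real functions $f=f_t$ of mean zero, with $\cS(f)\leq1$, for which the left side is at least $e^{-o(t)}$. The same then holds for the finer $\sigma$-algebra $\cF_p$, where $p=\theta_dt-m$ and $m$ is a small length to be chosen.

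The matrices $Q=u(x)k_0n_\infty^{-1}$ and $Q_p=u(x_p)k_0n_p^{-1}$ are tame, and they differ by $O(e^{-\kappa t})$ outside a rare event. Both stabilize $\R e_{d+1}$, so conjugation by $a_t$ enlarges neither them nor their difference. By \eqref{eq:end} and \eqref{eq:ninf},
\[
a_tu(x)z=(a_tQa_{-t})\,(e^{p\lambda}\Delta_p^{-1})\,e^{m\lambda^{(d)}}\,(c_pn_{p,\infty}c_p^{-1})\,Y_p.
\]
Use \eqref{eq:cp}, and replace $k_p$ by $\bar k_p=\bar k\varsigma$ as in \S\ref{sec:bar}. Outside a rare event, the point above is within $e^{-\kappa t/2}$ of
\[
Me^{m\lambda^{(d)}}\bar v\,Y_p.
\]
Here $M=a_tQ_pa_{-t}e^{p\lambda}\Delta_p^{-1}$ is tame and $\cF_p$-measurable, and $\bar v\in N\cap G_d$ is the lower right block of $n_{p,\infty}$ computed from the frame $\bar k_p$. For $g\in G$, put
\[
\Psi_g(y)=\int f\bigl(ge^{m\lambda^{(d)}}\bar vy\bigr)\,d\check\mu^{\otimes\N}(h_{p+1},h_{p+2},\dots).
\]
This function depends on the past only through $\bar k_p$. By the above, $\{|\Psi_M(Y_p)|\geq2\vartheta\}$ is frequent for some $\vartheta=e^{-o(t)}$.

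The set $\{\|g\|\leq e^{o(t)}\}$ is covered by $e^{o(t)}$ balls whose radius is a small multiple of $\vartheta$. So there are a deterministic $g$ with $\|g\|=e^{o(t)}$, and a frequent event, on which $\varsigma$ is constant, $\inj(Y_p)\geq e^{-o(t)}$ and $|\Psi_g(Y_p)|\geq\vartheta$. With $\varsigma$ fixed, the function $\Psi_g$ is $\cD_p$-measurable.

Take two independent copies of $\bar v$. By Lemma~\ref{lem:reg}(iii), their off-diagonal entries differ by at least $e^{-m/(2\theta_d)}$, except with probability $O(e^{-cm})$. Conjugation by $e^{m\lambda^{(d)}}$ multiplies this difference by $e^{m/\theta_d}$. Expanding the square and using \eqref{eq:mix}, we obtain the first of the bounds
\[
\|\Psi_g\|^2_{L^2(m_X)}\leq e^{-c_2m},\qquad\operatorname{Lip}(\Psi_g)\leq e^{C_2m}.
\]
The second follows by cutting off the event $\|\bar v\|>e^m$, which changes $\Psi_g$ uniformly by $O(e^{-cm})$; we make this change, and replace $\vartheta$ by $\vartheta/2$. The constants $c_2,C_2>0$ do not depend on $m$.

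Put $r=(C_2+1)m$. Let $\cB$ be the union of the cells of level $r$ which meet both $\{|\Psi_g|\geq\vartheta\}$ and $\{\inj\geq e^{-r/2}\}$. Then $|\Psi_g|\geq\vartheta/2$ on $\cB$. By Chebyshev's inequality, $\cB$ consists of at most $e^{Dr-c_2m/2}$ cells. But $\{Y_p\in\cB\}$ is frequent. For $m$ small enough, this contradicts Proposition~\ref{prop:high} with the parameter $c_2/(2C_2+2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Apply Proposition~\ref{prop:cond} to $f-m_X(f)$, with $\eta=1/2$.
\end{proof}

\begin{proposition}[Effective double equidistribution]\label{prop:double}
For each $\eta>0$ there is $c>0$ such that for all $t_2\geq(1+\eta)t_1\geq0$ and all smooth $f_1,f_2$,
\begin{multline*}
\Bigl|\int f_1(a_{t_1}u(x)z)f_2(a_{t_2}u(x)z)\,d\nu(x)-m_X(f_1)m_X(f_2)\Bigr|\\
\ll_\eta\cS(f_1)|m_X(f_2)|e^{-ct_1}+\cS(f_1)\cS(f_2)e^{-ct_2}.
\end{multline*}
\end{proposition}

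\begin{proof}
By Theorem~\ref{thm:dyn}, we may assume that $m_X(f_2)=0$. Choose $\eta'>0$ with $(1-\eta')(1+\eta)>1$, and put $p=\lfloor(1-\eta')\theta_dt_2\rfloor$. By \eqref{eq:xp}, replacing $x$ by $x_p$ in the first factor changes the integral by $O_\eta(\cS(f_1)\cS(f_2)e^{-ct_2})$. That factor is then $\cF_p$-measurable and bounded by $\cS(f_1)$. Proposition~\ref{prop:cond} at time $t_2$ finishes the proof.
\end{proof}

\section{Khintchine dichotomy from equidistribution}\label{sec:khin}

To apply the previous section we must check that $z_0=\Z^{d+1}$ is admissible. We use the following result of B\'enard--He \cite[Corollary 1.4]{BH25}. Suppose that $\mu$ is Zariski-dense and supported on finitely many algebraic matrices. Then (B) holds at $z$ as soon as there is $C$ such that, for every $R\geq2$, all points whose $\Gamma_\mu$-orbit has at most $R$ elements are at distance at least $C^{-1}R^{-C}$ from $z$.

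\begin{lemma}\label{lem:adm}
Under the assumptions of Theorem~\ref{thm:main}, the point $z_0$ is admissible.
\end{lemma}

\begin{proof}
We may assume that $\Gamma_\mu z_0$ is infinite, so that $\mu$ is finitely supported and algebraic. Let $y=\exp(w)z_0$, with $w\in\kg$ small, have an orbit of size at most $R$. Then $w\neq0$.

Let $g,g'$ be independent with law $\mu^{*n}$. The probability that $gy=g'y$ is at least $1/R$. The probability that $\Ad(g)w=\Ad(g')w$ is $O(e^{-cn})$, uniformly in $w$. Indeed, $\Ad(g)w$ lies in any given hyperplane with exponentially small probability \cite[Proposition 14.3]{BQ16}. So some word $\gamma=g'^{-1}g$ of length $O(\log R)$ fixes $y$ and does not commute with $w$.

Then $\gamma'=\exp(-w)\gamma\exp(w)$ lies in $\SL_{d+1}(\Z)$, and $0<\|\gamma-\gamma'\|\leq R^{O(1)}\|w\|$. The entries of $\gamma-\gamma'$ lie in a fixed number field and have height $R^{O(1)}$. Liouville's inequality gives $\|w\|\geq R^{-O(1)}$. Hence (B) holds.
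\end{proof}

The last ingredient is the following criterion. Its convergent half is due to Khalil--Luethi \cite[Theorem 9.1]{KL23}, and its divergent half to B\'enard--He--Zhang \cite[Theorem 9.3]{BHZ25}.

\begin{thm}[\cite{KL23,BHZ25}]\label{thm:crit}
Let $\nu$ be any probability measure on $\R^d$ satisfying the conclusions of Theorem~\ref{thm:dyn} and Proposition~\ref{prop:double} with $z=z_0$. Let $\psi:\N\to\R_{\geq0}$ be non-increasing. If $\sum\psi(q)^d<\infty$, then $\nu(W(\psi))=0$. Otherwise, for $\nu$-almost every $x$, the number of $(\mathbf p,q)$ with $1\leq q\leq n$ and $0\leq qx_i-p_i<\psi(q)$ for all $i$ is asymptotic to $\sum_{q\leq n}\psi(q)^d$.
\end{thm}

In \cite{BHZ25} the unipotent matrix has $x$ where ours has $-x$. The two conventions are exchanged by $\diag(-1,\dots,-1,1)$, which fixes $z_0$, commutes with $a_t$ and preserves $m_X$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
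By Lemma~\ref{lem:adm}, Theorem~\ref{thm:dyn} and Proposition~\ref{prop:double}, the measure $\nu$ satisfies the assumptions of Theorem~\ref{thm:crit}. This gives the dichotomy. The image of $\nu$ under a change of signs of the coordinates is the Furstenberg measure of a conjugate of $\mu$, which satisfies the same hypotheses. Apply the count of Theorem~\ref{thm:crit} to these $2^d$ images and add the results. No solution is counted twice, because almost surely no coordinate of $x$ is rational.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG26} G. Aggarwal and A. Gorodnik, \emph{Cone upgrade for effective equidistribution and weighted Khintchine--Schmidt theorem on fractals}, arXiv:2609.04953.

\bibitem{BH24} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

\bibitem{BH25} T. B\'enard and W. He, \emph{Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

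\bibitem{BHZ24} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.

\bibitem{BHZ25} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.

\bibitem{BQ12} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. 187 (2012).

\bibitem{BQ16} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{Bou10} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).

\bibitem{EFS11} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem{EMM98} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

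\bibitem{He20} W. He, \emph{Orthogonal projections of discretized sets}, J. Fractal Geom. 7 (2020).

\bibitem{HS12} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).

\bibitem{KL23} O. Khalil and M. Luethi, \emph{Random walks, spectral gaps, and Khintchine's theorem on fractals}, Invent. Math. 232 (2023).

\bibitem{KLW04} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004).

\bibitem{KM96} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996).

\bibitem{Lin25} Z. Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.

\bibitem{Mah84} K. Mahler, \emph{Some suggestions for further research}, Bull. Austral. Math. Soc. 29 (1984).

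\bibitem{PSS23} R. Prohaska, C. Sert and R. Shi, \emph{Expanding measures: random walks and rigidity on homogeneous spaces}, Forum Math. Sigma 11 (2023).

\bibitem{Sch60} W. M. Schmidt, \emph{A metrical theorem in Diophantine approximation}, Canad. J. Math. 12 (1960).

\bibitem{Sha26} L. Shao, \emph{Khintchine dichotomy for images of self-similar measures and almost random walks}, arXiv:2610.13099.

\bibitem{SW19} D. Simmons and B. Weiss, \emph{Random walks on homogeneous spaces and Diophantine approximation on fractals}, Invent. Math. 216 (2019).

\bibitem{Zha26} H. Zhang, \emph{On effective equidistribution for product-type self-affine measures}, arXiv:2610.22001.

\end{thebibliography}

\end{document}
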